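# Residual Ideals and the Embedding Problem for Affine Spaces

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

Let $K$ be a field and let $f=(f_1,\dots,f_n):\mathbb A^k_K\to\mathbb A^n_K$ be a closed embedding, so that the $f_i$ generate the $K$-algebra $K[X_1,\dots,X_k]$. We call $f$ *rectifiable* if some automorphism of $\mathbb A^n_K$ carries it to $(X_1,\dots,X_k,0,\dots,0)$.

Abhyankar and Moh [AM] and Suzuki [Sz] proved that in characteristic zero every embedding of the line in the plane is rectifiable. The general case is known as the Embedding Problem (see Kraft [Kr]).

**Question 0.1.** *Let $K$ have characteristic zero. Is every closed embedding $\mathbb A^k_K\to\mathbb A^n_K$ rectifiable?*

The answer is known in large codimension, by work of Craighero [C], Jelonek [J], Kaliman [Ka1], and Nori and Srinivas [Sr].

**Theorem 0.2.** *If $K$ is infinite and $n\ge 2k+2$, then every closed embedding $\mathbb A^k_K\to\mathbb A^n_K$ is rectifiable.*

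The proof uses the fact that a general projection to $\mathbb A^{n-1}$ is still an embedding. This fails for $n=2k+1$, where double points appear. For $n=2k+1$ and $K=\mathbb C$, rectification by a *holomorphic* automorphism was obtained by Kaliman [Ka2] for lines and by Feller and Stampfli [FS] in general. For polynomial automorphisms, we know of no pair $(k,n)$ with $k<n\le 2k+1$, other than $(1,2)$, for which an affirmative answer has been given.

Our **main result** (3.4) lowers the slope in Theorem 0.2 from $2$ to $7/4$.

**Theorem 0.3.** *Let $K$ be a field of characteristic zero and let $4n\ge 7k+6$. Then every closed embedding $\mathbb A^k_K\to\mathbb A^n_K$ is rectifiable.*

This settles the case $n=2k+1$ for every $k\ge2$, beginning with planes in $\mathbb A^5$. More generally, it settles the case $n=2k-r$ for every $k\ge 4r+6$. It does not answer Question 0.1 in full. In particular, it says nothing about hypersurfaces or about lines in $\mathbb A^3$.

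The plan of the proof comes from the solution of Nori's question by Bhatwadekar and Keshari ([BK], [Ke, Chapter 3]). They show, following Quillen [Q], that the elements of the base ring over which their problem is solvable form an ideal. They solve the local case, and they use a moving lemma to pass to a residual ideal in good position.

In our problem, the differences $f_i(p)-f_i(q)$ generate the ideal of the diagonal in $\mathbb A^k\times\mathbb A^k$. If some of them are omitted, the rest cut out the diagonal together with a residual scheme. We move this residual scheme to a special position. This produces a base ring over which Quillen's argument can be run, although the problem as stated has none. Working on the singular set of a projection inside the source is also the idea behind unknotting theorems in topology, such as [Z].

The same technique gives the following result (4.1), in any characteristic.

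**Theorem 0.4.** *Let $K$ be infinite. A closed embedding $\mathbb A^k_K\to\mathbb A^N_K$ becomes rectifiable in $\mathbb A^n_K\supset\mathbb A^N_K$ as soon as $2n\ge 2k+N+2$.*

Section 1 fixes conventions and recalls known facts. Section 2 proves a criterion for rectifiability. Section 3 contains the moving lemma and the main theorem, and Section 4 gives two further consequences.

## 1. Preliminaries

Throughout, $K$ is an infinite field and $\Omega$ is its algebraic closure. Points and finite subschemes are taken over $\Omega$. A *general* choice of parameters means a $K$-point of a suitable nonempty open subset of the affine space of parameters. The characteristic plays no role before (3.2).

**Definition 1.1.** Let $A$ be an algebra over a ring $R$. A tuple $f=(f_1,\dots,f_n)$ of elements of $A$ is an *embedding over $R$* if $R[f]=A$. We write $f\sim f'$ if $f'=\alpha(f)$ for an $R$-automorphism $\alpha$ of $\mathbb A^n_R$.

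If $A=R[z_1,\dots,z_m]$ is a polynomial ring, $f$ is *rectifiable over $R$* if $f\sim(z_1,\dots,z_m,0,\dots,0)$. This does not depend on the coordinate system $z$, because automorphisms of $\mathbb A^m_R$ extend to $\mathbb A^n_R$.

**Remark 1.2.** Split a tuple as $(t,y)$. Then $(t,y)\sim(Gt+b,\,y)$ whenever $G$ is an invertible matrix over $R$ and the entries of $b$ lie in $R[y]$. In particular, if $y$ is already an embedding, then $t$ may be replaced by any tuple of the same length.

**Notation 1.3.** An *arc* of a $K$-scheme of finite type is a point with values in $\Omega((\tau))$. It is *bounded* if it extends to $\Omega[[\tau]]$, and its *limit* is then its value at $\tau=0$. We write $|\cdot|$ for the $\tau$-adic absolute value.

We use two standard facts. First, every point in the closure of the image of a morphism is the limit of the image of an arc. Second, a morphism of affine $K$-schemes of finite type is finite if and only if every arc with bounded image is bounded.

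All our general position arguments are instances of the following dimension count.

**Lemma 1.4.** *Let $\mathcal C$ be a $K$-scheme of finite type, $P$ an affine space and $Z\subset\mathcal C\times P$ a closed subset. Suppose that each fibre of $Z\to\mathcal C$ has codimension at least $h$ in $P$. Then the general fibre of $Z\to P$ has dimension at most $\dim\mathcal C-h$. It is empty if this number is negative.*

**Lemma 1.5.** *Let $Z$ be an affine $K$-scheme of finite type with $\dim Z\le d$. Let $u,u'$ be two tuples of functions on $Z$, each defining a finite morphism to an affine space. Let $h=(h_1,\dots,h_r)$, where each $h_i$ is a general linear combination of the entries of $u$, or of the entries of $u'$.*

(1) *If $r\ge d$, then $h:Z\to\mathbb A^r$ is finite.*

(2) *If $Z$ is smooth, $u$ and $u'$ are embeddings and $r\ge 2d+1$, then $h$ is an embedding.*

*Proof.* Take the closure of the image of $(u,u')$ in the product of the two projective spaces. Let $\partial$ be the part of it lying at infinity in both factors. Then $\dim\partial<d$, so the linear forms $h_i$ have no common zero on $\partial$. If $p$ is an unbounded arc of $Z$, then $u(p)$ and $u'(p)$ are both unbounded, so the limit lies in $\partial$. Some $h_i$ does not vanish at this limit, and then $h_i(p)$ is unbounded. This proves (1).

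For (2), the subschemes of length two of $Z$ form a family of dimension at most $2d$. Being constant on a given one is a nontrivial linear condition on each $h_i$. By (1.4), $h$ is constant on none of them. A finite morphism with this property is a closed embedding. $\square$

The next result is due to Kaliman [Ka1] and to Nori and Srinivas [Sr]. It contains Theorem 0.2. We recall the proof, since its pattern is used again in (2.3).

**Theorem 1.6.** *Let $Z$ be a smooth affine $K$-scheme with $\dim Z\le d$, and let $k\ge 2d+2$. Then any two embeddings $u,u':Z\to\mathbb A^k$ are equivalent.*

*Proof.* Apply general linear automorphisms to $u$ and to $u'$. By (1.5), each tuple $(u'_1,\dots,u'_{i-1},u_{i+1},\dots,u_k)$ is then an embedding. By (1.2), we may replace $u_i$ by $u_i'$ for $i=1,\dots,k$ in turn. $\square$

## 2. Rectification Principle

The goal of this section is (2.5). We start with a local-global principle. It is Quillen's argument [Q], combined with the rescaling used by Bass, Connell and Wright [BCW] for locally polynomial algebras. Embeddings of lines over base rings were studied in [BR].

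**Lemma 2.1.** *Let $R$ be a polynomial ring over $K$, and let $y=(y_1,\dots,y_N)$ be an embedding of $R[z_1,\dots,z_m]$ over $R$. Suppose that for every maximal ideal $\mathfrak m$ of $R$ there is $s\notin\mathfrak m$ such that $y$ is rectifiable over $R_s$. Then $y$ is rectifiable over $R$.*

*Proof.* After a translation, we may assume that $y(0)=0$. Put $y_T(z)=T^{-1}y(Tz)$. This is a tuple of polynomials over $R[T]$, with $y_1=y$ and with $y_0$ the linear part of $y$. (In this proof, subscripts on $y$ denote values of $T$.) Let
$$\mathcal S=\{a\in R\ :\ y_T\sim y_{T+aU}\ \text{ over } R[T,U]\}.$$
The substitution $U\mapsto rU$ shows that $R\mathcal S\subset\mathcal S$. The substitution $T\mapsto T+aU$ shows that $\mathcal S$ is closed under addition. Thus $\mathcal S$ is an ideal.

Suppose that $y=\alpha(z,0)$ for an automorphism $\alpha$ over $R_s$. Then $\alpha(0)=0$, so $\alpha_T(Y)=T^{-1}\alpha(TY)$ is an automorphism over $R_s[T]$, and $y_T=\alpha_T(z,0)$. The automorphism
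$$\beta(T,U)=\alpha_{T+U}\circ\alpha_T^{-1}$$
carries $y_T$ to $y_{T+U}$. Both $\beta$ and $\beta^{-1}$ are the identity modulo $U$. Hence, for large $e$, the automorphism $\beta(T,s^eU)$ and its inverse are defined over $R[T,U]$. So $s^e\in\mathcal S$.

It follows that $\mathcal S$ lies in no maximal ideal, so $1\in\mathcal S$. Setting $T=0$ and $U=1$ gives $y\sim y_0$.

Since $z$ is a polynomial function of $y$, the linear map $y_0:R^m\to R^N$ has a left inverse. Its cokernel is projective, and therefore free by the Quillen–Suslin theorem [Q], [Su]. Hence $y_0\sim(z,0)$. $\square$

We turn to the local case. Having $N\ge 2m+2$ does not by itself allow us to repeat the proof of (1.6) near a point of the base. A projection that embeds one fibre may have double points in nearby fibres, arriving from infinity. We therefore keep track of limits of secants.

**Definition 2.2.** Let $R$ be an affine domain over $K$, and let $m\ge1$. Let $W$ be the blow-up of the diagonal in $\mathbb A^m_R\times_R\mathbb A^m_R$. Let $\mathcal L$ be the invertible sheaf on $W$ generated by the ideal of the diagonal.

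A function $h\in R[z]$ gives a section $\delta h=h(p)-h(q)$ of $\mathcal L$. The sections $\delta h_1,\dots,\delta h_r$ have no common zero exactly when $(h_1,\dots,h_r)$ is nonconstant on every subscheme of length two of every fibre. So an embedding $y=(y_1,\dots,y_N)$ over $R$ defines a morphism
$$\gamma:W\to\operatorname{Spec}R\times\mathbb P^{N-1}\times\mathbb P^{m-1},$$
whose last two components are $[\delta y]$ and $[\delta z]$. We denote by $\Sigma$ the closure of its image.

**Lemma 2.3.** *In the situation of (2.2), suppose that the fibre of $\Sigma$ over a maximal ideal $\mathfrak m$ has dimension at most $N-2$. Then $y$ is rectifiable over $R_s$ for some $s\notin\mathfrak m$.*

*Proof.* Apply general linear automorphisms, with coefficients in $K$, to $y$ and to $z$. For $1\le i\le m$, put
$$h^{(i)}=(z_1,\dots,z_{i-1},y_{i+1},\dots,y_N).$$
These are $N-1$ general linear forms, each on one of the two projective factors. By (1.4), they have no common zero on the fibre of $\Sigma$ over $\mathfrak m$. Since $\Sigma$ is proper over $R$, there is $s\notin\mathfrak m$ such that, for every $i$, they have no common zero on the part of $\Sigma$ over $\operatorname{Spec}R_s$.

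We claim that $h=h^{(i)}$ is an embedding over $R_s$. By (2.2), it is nonconstant on subschemes of length two of the fibres. It remains to see that it is finite.

Let $p$ be an unbounded arc of $\mathbb A^m_{R_s}$ whose image in $\mathbb A^{N-1}_{R_s}$ is bounded. Then $z(p)$ is unbounded. So is $y(p)$, because the entries of $z$ lie in $R[y]$. Let $q$ be the arc with $z(q)=0$ lying over the same arc of $\operatorname{Spec}R_s$. At $(p,q)$, the vectors $\delta y$ and $\delta z$ are unbounded while $\delta h$ is bounded. So all entries of $h$ vanish at the limit of $\gamma(p,q)$. This contradicts the choice of $s$ and proves the claim.

By (1.2), we may now replace $y_i$ by $z_i$ for $i=1,\dots,m$ in turn, and then replace the remaining entries by $0$. $\square$

The following elementary fact will be used to control limits of secants.

**Lemma 2.4.** *Let $u,u',\lambda,\mu\in\Omega((\tau))$ with $\lambda+\mu=1$ and $|\lambda|\le|\mu|$. If $\lambda u+\mu u'$ and $\lambda u^2+\mu u'^2$ are bounded, then $u'$ is bounded.*

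*Proof.* Put $c=\lambda u+\mu u'$. Then $\lambda\mu(u-u')^2=\lambda u^2+\mu u'^2-c^2$ is bounded. Since $|\lambda|\le|\mu|$, the element $\lambda(u-u')$ is bounded too. Finally, $u'=c-\lambda(u-u')$. $\square$

We can now prove the main result of this section.

**Theorem 2.5** (Rectification Principle). *Let $A=K[x_1,\dots,x_j,z_1,\dots,z_m]$ be a polynomial ring. Let $y=(y_1,\dots,y_N)$ be a tuple of elements of $A$ such that*
$$z_1,\dots,z_m\in K[y]\qquad\text{and}\qquad N\ge 2m+2 .$$
*Then the embedding $(x,y)$ is rectifiable over $K$.*

*Proof.* We may assume that $m\ge1$. Put $k=j+m$ and $\Pi=\mathbb P^{N-1}\times\mathbb P^{m-1}$. Consider the closed embedding
$$v=(x_1,\dots,x_j,\ z_1,\dots,z_m,\ z_1^2,\dots,z_m^2):\ \mathbb A^k\to\mathbb A^{k+m}\subset\mathbb P^{k+m}.$$
Let $H$ be the hyperplane at infinity, and let $\mathbb G$ be the Grassmannian of lines in $\mathbb P^{k+m}$.

**Step 1: choice of a base.** Let $\Gamma_1\subset\mathbb P^{k+m}\times\Pi$ be the closure of the set of points
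$$\big(v(p),\,[y(p)],\,[z(p)]\big),\qquad y(p)\neq0,\ z(p)\neq0 .$$
Let $\Gamma_2\subset\mathbb G\times\Pi$ be the closure of the set of points
$$\big(\text{the line through }v(p)\text{ and }v(q),\ [y(p)-y(q)],\ [z(p)-z(q)]\big),\qquad z(p)\ne z(q).$$
Here $y(p)\neq y(q)$, because the entries of $z$ lie in $K[y]$.

These sets are irreducible, of dimensions at most $k$ and $2k$. Let $\Gamma_i^\infty\subset\Gamma_i$ be the subset where the point, respectively the line, lies in $H$. It is a proper closed subset, so
$$\dim\Gamma_1^\infty\le k-1,\qquad \dim\Gamma_2^\infty\le 2k-1 .$$

Now choose general linear combinations $w_1,\dots,w_j$ of the entries of $v$, and view them as linear forms on $H$. Let $\Delta_i\subset\Gamma_i^\infty$ be the subset where all of them vanish on the point, respectively on the line. Vanishing at a point is one condition on a linear form, and vanishing on a line is two. So (1.4) gives
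$$\dim\Delta_1\le m-1,\qquad\dim\Delta_2\le 2m-1.$$

We have $w=Gx+g(z)$ with $G\in GL_j(K)$. Hence $(w,z)$ is a coordinate system of $A$. The entries of $g(z)$ lie in $K[y]$, so $(x,y)\sim(w,y)$ by (1.2).

Put $R=K[w]$. Then $A=R[z]$, and $y$ is an embedding over $R$. Let $W$, $\gamma$ and $\Sigma$ be as in (2.2).

**Step 2: every fibre of $\Sigma$ has dimension at most $2m$.** Fix a point $a$ of $\operatorname{Spec}R$ and let $\xi\in\Pi$ be a point of the fibre $\Sigma_a$. Then $(a,\xi)$ is the limit of $\gamma(p,q)$ for two distinct arcs $p,q$ of $\mathbb A^k$ such that $w(p)=w(q)$ is bounded with limit $a$. In particular $z(p)\ne z(q)$. Note that $p$ is bounded if and only if $z(p)$ is, and likewise for $q$. There are three cases.

*Both arcs are bounded.* Then $(p,q)$ is a bounded arc of $W$. So $\xi$ lies in the image of the fibre $W_a$, which has dimension $2m$.

*Exactly one arc is unbounded,* say $p$. Then $z(p)$ and $y(p)$ are unbounded, so $\xi$ is the limit of $([y(p)],[z(p)])$. The limit of $v(p)$ lies in $H$. The forms $w_i$ vanish at it, because $w(p)$ is bounded. So $\xi$ lies in the image of $\Delta_1$ in $\Pi$.

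*Both arcs are unbounded.* Let $\Lambda\in\mathbb G$ be the limit of the line through $v(p)$ and $v(q)$. We claim that $\Lambda\subset H$.

Otherwise, a point of $\Lambda$ outside $H$ lifts to a bounded point $\lambda v(p)+\mu v(q)$ of the line, with $\lambda+\mu=1$. By symmetry, we may assume that $|\lambda|\le|\mu|$. The functions $z_i$ and $z_i^2$ are entries of $v$, so (2.4) shows that every $z_i(q)$ is bounded. This is a contradiction, and the claim follows.

The line through $v(p)$ and $v(q)$ lies in the hyperplane $w_i=w_i(p)$. Hence $\Lambda$ lies in the closure of the hyperplane $w_i=a_i$. Since $\Lambda\subset H$, the form $w_i$ vanishes on $\Lambda$. So $\xi$ lies in the image of $\Delta_2$ in $\Pi$.

The three sets we have found all have dimension at most $2m$. Therefore $\dim\Sigma_a\le 2m$.

**Step 3: patching.** Since $2m\le N-2$, Lemma 2.3 applies at every maximal ideal of $R$. By (2.1), $y\sim(z,0)$ over $R$. An $R$-automorphism of $\mathbb A^N_R$ is a $K$-automorphism of $\mathbb A^{j+N}_K$. Thus
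$$(x,y)\sim(w,y)\sim(w,z,0)$$
over $K$. As $(w,z)$ is a coordinate system of $A$, the proof is complete. $\square$

## 3. Main Theorem

In this section $A=K[X_1,\dots,X_k]$. We take $W$ and $\mathcal L$ as in (2.2) with $R=K$, so that $W$ is the blow-up of the diagonal in $\mathbb A^k\times\mathbb A^k$. For a tuple $y=(y_1,\dots,y_N)$ of elements of $A$, the *residual scheme* $\mathcal D(y)\subset W$ is the zero scheme of $\delta y_1,\dots,\delta y_N$. This is the usual double point scheme (see [F, §9.3]).

The following description of it is well known. We include a proof because the scheme structure matters.

**Lemma 3.1.** *Suppose that $A$ is finite over $B=K[y]$ and that all fibres of $y:\mathbb A^k\to\mathbb A^N$ have length at most two. Let $\mathfrak c=\{b\in B: bA\subset B\}$ be the conductor. Then the first projection maps $\mathcal D(y)$ isomorphically onto $\operatorname{Spec}(A/\mathfrak c)$.*

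*Proof.* Let $I\subset A\otimes_KA$ be the ideal of the diagonal. It is generated by a regular sequence, so $W=\operatorname{Proj}\operatorname{Sym}(I)$. Hence $\mathcal D(y)=\operatorname{Proj}\operatorname{Sym}(J)$, where
$$J=I/(\delta y_1,\dots,\delta y_N)=\ker(A\otimes_BA\to A).$$

The assertion is local on $\operatorname{Spec}B$. By Nakayama's lemma, we may assume that $A=B+B\theta$ for some $\theta\in A$. Then $A/B\cong B/\mathfrak c$. As a module over the first factor $A$,
$$J\cong (A\otimes_BA)/(A\otimes1)\cong A\otimes_B(A/B)\cong A/\mathfrak c,$$
and it is generated by $1\otimes\theta-\theta\otimes1$.

So $J$ is a cyclic $A\otimes_BA$-module, and $\mathcal D(y)$ is the spectrum of $(A\otimes_BA)/\operatorname{Ann}J$. The displayed isomorphism shows that $A$ maps onto this ring with kernel $\mathfrak c$. $\square$

**Lemma 3.2** (Moving Lemma). *Let $K$ have characteristic zero. Let $(t,y)=(t_1,\dots,t_j,y_1,\dots,y_N)$ be an embedding of $A$ over $K$, where $2N>3k$. Then $(t,y)\sim(t,y')$ for a tuple $y'$ with the following properties.*

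(i) *$A$ is finite over $B=K[y']$.*

(ii) *If $\mathfrak c$ is the conductor of $B$ in $A$, then $D=\operatorname{Spec}(A/\mathfrak c)$ is empty or smooth of dimension $2k-N$.*

*Proof.* Let $y'_1,\dots,y'_N$ be general linear combinations of the elements $y_i$, $t_a$ and $t_at_b$. Then $y'=Gy+g(t)$ with $G\in GL_N(K)$, so $(t,y')\sim(t,y)$. Since $N\ge k$, property (i) follows from (1.5).

We next show that the fibres of $y'$ have length at most two. A longer fibre would contain a subscheme $\zeta$ of length three. Since $(t,y')$ is an embedding, $t$ would embed $\zeta$ in $\mathbb A^j$.

The subschemes of length three of $\mathbb A^k$ that are embedded by $t$ form a family of dimension at most $3k$. For any such $\zeta$, the polynomials of degree at most two in $t$ map onto the coordinate ring of $\zeta$. So being constant on $\zeta$ imposes two independent linear conditions on each $y_i'$. As $2N>3k$, Lemma 1.4 shows that $y'$ is constant on no such $\zeta$.

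Finally, the sections $\delta y_i$ and $\delta t_a$ generate $\mathcal L$. Thus $\delta y'_1,\dots,\delta y'_N$ are general members of a base point free linear system on the smooth variety $W$. By Bertini's theorem in characteristic zero, $\mathcal D(y')$ is empty or smooth of dimension $2k-N$. Property (ii) now follows from (3.1). $\square$

The next step changes coordinates in the source. In the new coordinates, two points with the same image under $y$ have the same last $k-j$ coordinates.

**Proposition 3.3.** *Let $(t,y)=(t_1,\dots,t_j,y_1,\dots,y_N)$ be an embedding of $A$ over $K$. Suppose that $A$ is finite over $B=K[y]$, and let $\mathfrak c$ be the conductor. Suppose that $D=\operatorname{Spec}(A/\mathfrak c)$ is smooth of dimension at most $d$, where $d\geq 0$ and*
$$k\ge 2d+2,\qquad m:=k-j\ge d .$$
*Then $A$ has a coordinate system $(x_1,\dots,x_j,z_1,\dots,z_m)$ with $x_i-t_i\in B$ and $z_i\in B$ for all $i$.*

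*Proof.* If $D$ is empty, then $B=A$ and any coordinate system will do. Otherwise, let $b_1,\dots,b_k$ be general linear combinations of $y_1,\dots,y_N$, and put
$$u=(t_1+b_1,\dots,t_j+b_j,\ b_{j+1},\dots,b_k).$$
We claim that $u$ restricts to a closed embedding $D\to\mathbb A^k$.

The restriction of $y$ to $D$ is finite and $m\ge d$. By (1.5), the last $m$ entries of $u$ already define a finite morphism on $D$.

Let $\xi\subset D$ be a subscheme of length two. If $y$ is constant on $\xi$, then $t$ is not, and hence $u$ is not. If $y$ is nonconstant on $\xi$, then the constancy of $u$ on $\xi$ imposes one affine linear condition on each $b_i$, that is, $k$ conditions in all. These subschemes $\xi$ form a family of dimension at most $2d<k$. By (1.4), $u$ is constant on none of them. This proves the claim.

Apply (1.6) to the inclusion $D\subset\mathbb A^k$ and to $u|_D$. We obtain an automorphism of $\mathbb A^k$ that agrees with $u$ on the scheme $D$. Its components form a coordinate system $(x,z)$ of $A$ that is congruent to $u$ modulo $\mathfrak c$. Since $\mathfrak c\subset B$ and all $b_i\in B$, this coordinate system has the required properties. $\square$

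**Theorem 3.4.** *Let $K$ be a field of characteristic zero and let $4n\ge7k+6$. Then every closed embedding $f:\mathbb A^k_K\to\mathbb A^n_K$ is rectifiable.*

*Proof.* By (1.6), we may assume that $n\le 2k+1$. Put
$$j=2k+2-n,\qquad m=k-j,\qquad N=n-j,\qquad d=2k-N .$$
Then $j\ge1$, $N=2m+2$ and $d=2j-2\ge0$. The hypothesis $4n\ge 7k+6$ says exactly that $k\ge2d+2$. It follows that
$$2N=4k-2d>3k\qquad\text{and}\qquad m\ge 2d+2-j\ge d .$$

Write $f=(t,y)$, where $t$ consists of the first $j$ entries. By the Moving Lemma (3.2), we may assume that $A$ is finite over $B=K[y]$, and that the conductor defines a smooth scheme of dimension at most $d$.

By (3.3), there is a coordinate system $(x,z)$ of $A$ with $x_i-t_i\in B$ and $z_i\in B$ for all $i$. The first condition gives $f\sim(x,y)$, by (1.2). The second condition and the equality $N=2m+2$ are the hypotheses of the Rectification Principle (2.5). Hence $f$ is rectifiable. $\square$

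**Remark 3.5.** For $n=2k+1$ we have $j=1$ and $d=0$. The scheme $D$ is then a finite reduced set, and (3.3) only moves finitely many points of $\mathbb A^k$. This is possible for $k\ge2$ but not for $k=1$, which is why the argument does not reach lines in $\mathbb A^3$.

## 4. Some Auxiliary Results

We record two further consequences. The first uses only Section 2, so it holds in every characteristic.

Let $f:\mathbb A^k\to\mathbb A^N$ be a closed embedding. By (1.2) and (1.6), it becomes rectifiable in $\mathbb A^n$ once $n\ge\min(N+k,\,2k+2)$. The following result needs only about half as many extra coordinates as the bound $2k+2$.

**Theorem 4.1.** *Let $K$ be an infinite field and let $f:\mathbb A^k_K\to\mathbb A^N_K$ be a closed embedding. If $n\ge N$ and $2n\ge2k+N+2$, then $(0,\dots,0,f):\mathbb A^k_K\to\mathbb A^n_K$ is rectifiable.*

*Proof.* Put $j=n-N$. If $j\ge k$, the result follows from (1.2). Otherwise, put $m=k-j$, $x=(X_1,\dots,X_j)$ and $z=(X_{j+1},\dots,X_k)$.

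Since $K[f]=K[X_1,\dots,X_k]$, we have $(0,f)\sim(x,f)$, and the entries of $z$ lie in $K[f]$. The inequality $2n\ge 2k+N+2$ is equivalent to $N\ge2m+2$. Now apply (2.5). $\square$

For example, every hypersurface of $\mathbb A^{k+1}$ isomorphic to $\mathbb A^k$ becomes rectifiable in $\mathbb A^n$ when $2n\ge3k+3$.

Our second consequence concerns generators of ideals. Let $I$ be an ideal of $K[Y_1,\dots,Y_n]$ whose quotient is a polynomial ring in $k$ variables. The theorems of Mohan Kumar [MK] and Mandal [M] lift a basis of $I/I^2$ to generators of $I$ when $n\ge 2k+2$. In the range of (3.4), the lift can be chosen to consist of variables.

**Corollary 4.2.** *Let $I$ be as above. Suppose that $K$ has characteristic zero and $4n\ge7k+6$. Then every basis of $I/I^2$ lifts to generators of $I$ that are part of a coordinate system of $K[Y_1,\dots,Y_n]$.*

*Proof.* By (3.4), we may assume that $I=(Y_{k+1},\dots,Y_n)$. Any basis of $I/I^2$ is obtained from the classes of $Y_{k+1},\dots,Y_n$ by a matrix in $GL_{n-k}(K[Y_1,\dots,Y_k])$. Apply the same matrix to $Y_{k+1},\dots,Y_n$. The resulting elements generate $I$, and together with $Y_1,\dots,Y_k$ they form a coordinate system. $\square$
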